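# Automorphy of the Dwork family in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mirror Calabi–Yau $n$-fold $X_\psi$ arising from the Dwork family is automorphic, for every $n\ge1$ and every totally real parameter $\psi$ such that $(n+2)\psi$ is not an algebraic integer. Automorphy holds over the ground field, so the $L$-function is entire. The same is proved for hypergeometric motives of any rank with a tame place of maximally unipotent reduction. The proof follows a chain of congruences between hypergeometric motives, using an automorphy lifting theorem with no condition on the residual image.

*MSC2020:* 11F80, 11G40, 14J32. *Keywords:* Dwork family, hypergeometric motive, automorphy lifting, Fargues–Fontaine curve.

## 1. Introduction

Let $n\ge1$ and $N=n+2$. The Dwork family is
$$W_\psi:\quad x_0^N+\dots+x_{n+1}^N=N\psi\,x_0\cdots x_{n+1},$$
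and the mirror variety $X_\psi$ is obtained from its quotient by $G=\{(\zeta_i)\in\mu_N^N:\prod\zeta_i=1\}$. Movasati and Nikdelan [MN] attach a vector field to this family. They solve it by quasi-modular forms for $n=1,2$, and observe that no modular property is known for $n\ge3$.

We treat the arithmetic form of the modularity question. Let $V_\psi$ be the $G$-invariant part of the primitive middle $p$-adic cohomology of $W_\psi$. It has rank $n+1$ and all its Hodge numbers are one.

**Theorem 1.1.** *Let $n\geq1$, let $K$ be a totally real number field, and let $\psi\in K$ be such that $N\psi$ is not an algebraic integer. There is a regular algebraic cuspidal automorphic representation $\pi$ of $\mathrm{GL}_{n+1}(\mathbb A_K)$ whose $p$-adic Galois representation is $V_\psi$ for every $p$. In particular $L(V_\psi,s)=L(\pi,s-n/2)$ is entire and satisfies the expected functional equation.*

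For example, every mirror quintic over $\mathbb Q$ with $5\psi\notin\mathbb Z$ is modular. The hypothesis is the analogue of a non-integral $j$-invariant. Integral values of $N\psi$, which include the Fermat fibre, are not covered. The theorem concerns $L$-functions, and says nothing about the $q$-expansions of [MN].

The method applies to the hypergeometric representations $\rho_{\beta,t}$ of Section 2, which have exponents $0,\dots,0$ at the origin and $\beta_1,\dots,\beta_r$ at infinity.

**Theorem 1.2.** *Let $r\ge2$, and let $\beta_1,\dots,\beta_r\in\mathbb Q/\mathbb Z$ be non-zero, with common denominator $m\ge3$. Let $K$ be totally real and $t\in K\setminus\{0,1\}$. If $t$ has positive valuation at some place not dividing $m$, then $\rho_{\beta,t}$ is automorphic over $K(\zeta_m)$.*

The Dwork family is the main tool in the potential automorphy theorems of [HSBT]. By [BLGGT, PT], $V_\psi$ becomes automorphic over an unspecified extension of $K$, so its $L$-function is meromorphic. For the quintic, residual automorphy modulo 2 is studied in [TY]. We know of no earlier result giving automorphy over the ground field for infinitely many fibres when $n\ge3$.

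Removing the denominators of $\beta$ one prime at a time is Darmon's strategy in rank two [Dar]; see [GPR, HM] for recent work. In higher rank it meets small primes, arbitrary residual images and wild reduction. The residually reducible lifting theorems of [ANT] and, in rank two, of [DT] do not apply there.

We therefore prove a lifting theorem (Theorem 5.1). The closest work is Thorne's [Th], which shows in rank two that a congruence of bounded depth to a modular representation implies modularity, with a bound that survives base change. We use the same uniformity, in the style of [FKP]. To start from a congruence of depth one, we join the two representations by a family over the cyclotomic tower.

We also use the pseudodeformation theory of Newton and Thorne [NT], and Harris's tensor product trick in the form given in [BLGGT]. That trick needs potential diagonalizability, which we prove for all regular potentially crystalline representations (Proposition 4.2). For the case of rank three and minimal weight see [BLL].

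Section 2 introduces the hypergeometric representations, and Section 3 determines their reduction types. Sections 4 and 5 construct local and global families of Galois representations. Section 6 propagates automorphy along these families, and Section 7 changes the local component at $p$. The two theorems are proved in Section 8.

## 2. Hypergeometric motives

Let $F$ be an imaginary CM field, $F^+$ its maximal totally real subfield, and $c$ a complex conjugation. The cyclotomic character $\epsilon$ has Hodge–Tate weight $-1$.

We call $\rho:G_F\to\mathrm{GL}_r(\overline{\mathbb Q}_p)$ *polarized* if it is almost everywhere unramified, de Rham at $p$, and has a perfect symmetric pairing with
$$\langle\rho(g)x,\rho(cgc)y\rangle=\epsilon^{1-r}(g)\langle x,y\rangle .$$
It has *weight zero* if its Hodge–Tate weights are $0,\dots,r-1$ at every embedding. It is *good* at $v$ if the monodromy operator of its Weil–Deligne representation vanishes, and *Steinberg* at $v$ if this operator is regular nilpotent. We write $\bar\rho$ for the semisimplified reduction.

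Automorphy has the meaning of [BLGGT, §2.1]. For representations which remain irreducible, it ascends and descends along soluble CM extensions [BLGGT, Lemma 2.2.2].

Consider the following condition.

**(R)** The group $\rho(G_{F(\zeta_{p^\infty})})$ is irreducible, and its elements with distinct eigenvalues are dense in it.

**Lemma 2.1.** *Let $\rho$ be semisimple and Steinberg at some place, and let $F'/F$ be finite. The Zariski closure $H$ of $\rho(G_{F'(\zeta_{p^\infty})})$ contains a principal $\mathrm{SL}_2$ of $\mathrm{GL}_r$, and each component of $H$ contains a scalar. In particular (R) holds over $F'$.*

*Proof.* The Zariski closure of $\rho(G_F)$ is reductive, and the monodromy operator is a regular nilpotent element of its Lie algebra. The group $H$ contains the derived group of the identity component, so Jacobson–Morozov gives the first claim.

The regular nilpotent elements of $\mathrm{Lie}\,H$ are then regular in $\mathfrak{gl}_r$. The corresponding $\mathfrak{sl}_2$-triples are conjugate under $H^0$. So each component contains an element centralizing one of them, and this element is scalar by Schur's lemma. ∎

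For $\beta$ as in Theorem 1.2, let $\mathcal H_\beta$ be the $\beta$-eigenspace for $\mu_m^r$ in the compactly supported cohomology, in degree $r-1$, of the family
$$(1-y_1^m)\cdots(1-y_r^m)=z .$$
It is the multiplicative convolution of $r$ Kummer sheaves in $1-x$. The following facts are in [K1, §8.4] and [K2].

* $\mathcal H_\beta$ is lisse of rank $r$ and pure of weight $r-1$ on $\mathbb P^1\setminus\{0,1,\infty\}$ over $\mathbb Z[\zeta_m,1/mp]$. The eigenspace vanishes in other degrees, and forgetting supports is an isomorphism on it.
* It is geometrically irreducible and rigid: $H^1(\mathbb P^1,j_*\mathrm{End}\,\mathcal H_\beta)=0$.
* Its monodromy is regular unipotent at $0$, has eigenvalues $e^{2\pi i\beta_j}$ at $\infty$, and is a pseudo-reflection of determinant $e^{-2\pi i\sum\beta_j}$ at $1$, for a suitable orientation.

We call $\beta$ *separated* if the $\beta_j$ are distinct and $\sum\beta_j\neq0$. The monodromies at $1$ and $\infty$ then have finite order.

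Let $\rho_{\beta,t}$ be the semisimplified stalk at $t\in K$, a representation of $G_F$ with $F=K(\zeta_m)$. Since $t$ is real, $c$ exchanges the eigenspaces $\beta$ and $-\beta$, and $x\cup cy$ gives a polarization. Regular unipotent monodromy forces all Hodge numbers to be one, so the weight is zero.

By [PT, Theorem 2.1 and Corollary 2.2], a pure, regular, totally odd polarized compatible system is potentially a sum of automorphic ones. Its Weil–Deligne representations are pure and independent of $p$ at *every* place. So the reduction type of $\rho_{\beta,t}$ does not depend on $p$. If it is Steinberg somewhere, it is irreducible and potentially automorphic.

**Lemma 2.2.** *If $\beta-\beta'$ has $p$-power order, then $\mathcal H_\beta$ and $\mathcal H_{\beta'}$ have isomorphic semisimplified reductions, as sheaves over $\mathbb Q(\zeta_m)$ for a common denominator $m$. If $\beta$ has $p$-power order, then $\bar\rho_{\beta,t}$ is trivial.*

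*Proof.* Up to inversion, the reversed characteristic polynomial of Frobenius at $z\in\mathbb F_q$ is the $L$-function of $\prod\chi_j(1-x_j)$ on $\{\prod x_j=z,\ x_j\ne1\}$, where $\chi_j$ is the character attached to $\beta_j$. The reduction of this Euler product depends only on the reductions of the $\chi_j$.

If these are trivial, it is the reduction of the zeta function of a combination of split tori. As $q\equiv1\pmod p$ in that case, it is a power of $1-T$. Now apply the Chebotarev and Brauer–Nesbitt theorems. ∎

For the Dwork family take $\beta^D=(1/N,\dots,(N-1)/N)$ and $t=\psi^{-N}$. The local system $V$ and the pull-back of $\mathcal H_{\beta^D}$ are geometrically isomorphic and irreducible [K3]. Their Hodge–Tate weights agree, so
$$V_\psi^{\rm ss}|_{G_{K(\zeta_N)}}\cong\rho_{\beta^D,t}\otimes\kappa\tag{2.1}$$
for a character $\kappa$ of finite order.

## 3. Reduction at a finite place

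Let $v$ be a place of $F$ of residue characteristic $l$, and let $p\ne l$. We use that a Galois cover of degree prime to $l$ is trivial over an open disc, and Kummer over an annulus or a punctured disc [Ber, §6].

We say that **$U(v,p)$** holds for $(\beta,t)$ if there is $R$ with $|t|_v<R\le1$ such that each element of the geometric monodromy group of the $p$-adic sheaf $\mathcal H_\beta$ on $0<|z|_v<R$ has a single eigenvalue in characteristic $p$. By Lemma 2.2, this is unchanged when $\beta$ is altered by elements of $p$-power order.

**Proposition 3.1.**

1. *If $U(v,p)$ holds, then $\rho_{\beta,t}$ is Steinberg at $v$.*
2. *If $\beta$ is separated and $\rho_{\beta,t}$ is not good at $v$, then $U(v,p)$ holds for all $p\ne l$.*
3. *$U(v,p)$ holds for all $p\neq l$ if $|t|_v<1$ and the order of $\beta$ is prime to $l$. It also holds if $\beta=\beta^D$ and $|t|_v<|N^N|_v$.*

*Proof.* (1) The projective monodromy group of the punctured disc is pro-$p$. It is therefore generated by the regular unipotent monodromy at $0$. Frobenius at $t$ scales the logarithm of this element by $q_v^{\pm1}$, so its eigenvalues are $\alpha,\alpha q_v,\dots,\alpha q_v^{r-1}$. Purity forces the monodromy operator to be regular.

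(2) Let $Y\to\mathbb P^1$ be a Galois cover which trivializes a lattice of $\mathcal H=\mathcal H_\beta$ modulo $p^2$. After extending $F_v$, the monodromy on $Y$ is pro-$p$ and torsion free. Moreover $Y$, marked at the points above $0,1,\infty,t$, has a semistable model whose quotient is a semistable model of $\mathbb P^1$.

The sheaf is tame on this model, so each component of the special fibre has a monodromy logarithm. At a node, the difference of the two logarithms is a non-zero multiple of the logarithm of the geometric monodromy of the annulus at that node.

On a component carrying a point above $t$, the logarithm is the monodromy operator at $t$, so it is non-zero. On a component carrying a point above $\infty$, it is nilpotent and commutes with the monodromy at $\infty$, so it is zero. Hence some annulus $\mathbb A\subset\mathbb P^1$ separating $t$ from $\infty$ has a non-zero nilpotent monodromy logarithm $N_{\mathbb A}$.

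Write $\mathbb A=D_1\cap D_2$ with open discs $D_1\ni t$ and $D_2\ni\infty$. For an open set $D$, let $\mathcal A(D)$ be the algebra of geometric endomorphisms of $\mathcal H|_{D\setminus\{0,1,\infty\}}$. Then $N_{\mathbb A}$ is central in $\mathcal A(\mathbb A)$, and all elements of $\mathcal A(D_2)$ are semisimple.

Apply Mayer–Vietoris to $j_*\mathrm{End}$ of a lattice modulo each power of $p$. The comparison theorem of [Ber] and rigidity give
$$\mathcal A(\mathbb A)=\mathcal A(D_1)+\mathcal A(D_2).\tag{3.1}$$

*Suppose that $0\in D_2$.* Elements of $\mathcal A(D_2)$ are semisimple and commute with a regular unipotent, so they are scalar. Thus $\mathcal A(\mathbb A)=\mathcal A(D_1)$.

On $\mathbb A$, the sheaf is a sum of tensor products of a representation with finite image and a unipotent block. Choose such a summand with a block of size $k\ge2$. It extends over $D_1\setminus\{1\}$, as a local system of free modules over $\overline{\mathbb Q}_p[N_{\mathbb A}]/(N_{\mathbb A}^k)$.

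Write its determinant over this ring, modulo $N_{\mathbb A}^2$, as $a(1+bN_{\mathbb A})$. Then $b$ is an additive character of $\pi_1(D_1\setminus\{1\})$ which is non-zero on $\mathbb A$. It vanishes on the finite monodromy at $1$, so it gives a non-trivial pro-$p$ cover of a disc. This is impossible.

*Hence $0\in D_1$*, and $\mathcal A(D_1)\subset\overline{\mathbb Q}_p[N_0]$, where $N_0$ is the monodromy logarithm at $0$. Write $N_{\mathbb A}=A_1+A_2$ as in (3.1). Since $N_{\mathbb A}$ is central, $A_1$ and $A_2$ commute. As $A_2$ is semisimple and $A_1$ has a single eigenvalue, $A_2$ is scalar.

So $N_{\mathbb A}\in\mathcal A(D_1)$ is a polynomial in $N_0$. Frobenius scales $N_{\mathbb A}$ and $N_0$ by the same factor, so they are proportional. The monodromy of $D_1$ therefore commutes with a regular nilpotent, and each of its elements has a single eigenvalue. In particular $1\notin D_1$. This is $U(v,p)$.

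(3) In the first case $\mathcal H_\beta$ is lisse on $\mathcal O_{F_v}[[z]][1/z]$. By Abhyankar's lemma, the monodromy at $0$ generates that of the punctured unit disc.

For $\beta^D$, put $w=z/N^N$ and consider the hypersurface
$$y_1+\dots+y_N=1,\qquad y_1\cdots y_N=w$$
in a torus. For $w=(N\psi)^{-N}$ it is the quotient by $G$ of the locus $\prod x_i\ne0$ in $W_\psi$. The complement of this locus does not depend on $\psi$. So a Kummer twist of $\mathcal H_{\beta^D}$ is a geometric subquotient of the compactly supported cohomology of this family.

The hypersurface is nondegenerate for its Newton polytope over $\mathbb Z[w^{\pm1},(1-N^Nw)^{-1}]$. Indeed, the vertices of each proper face are part of a lattice basis, and a singular point would have all $y_i=1/N$. So its cohomology is lisse there once $p$ is inverted, and the previous argument applies to $0<|w|_v<1$. ∎

## 4. Families of local Galois representations

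In this section $K$ is a finite extension of $\mathbb Q_l$. Two $p$-adic representations of $G_K$ *connect* if, after a finite extension of $K$, both are specializations of a continuous representation over a smooth connected affinoid. When $l=p$ we require all specializations to be semistable. This relation is compatible with sums and tensor products.

We write $\rho\approx\rho'$ if the specializations can be taken to be crystalline. This relation is transitive. Indeed, after a change of bases and a finite extension, a chain of such families maps to the generic fibre of a crystalline lifting ring of the trivial residual representation. This space is smooth [Kis], so two points of a connected component lie in a smooth connected affinoid.

**Lemma 4.1.** *Two representations of the same rank connect in each of the following cases: $l\ne p$ and both are good; $l\ne p$ and both are Steinberg; $l=p$ and both are Steinberg of weight zero. Also, potentially crystalline characters with the same weights are related by $\approx$.*

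*Proof.* Unramified representations are joined by interpolating the logarithm of Frobenius, after a finite extension. This gives the first case and the statement on characters. It also gives the second case, where the two representations are potentially unramified twists of each other.

In the third case, weak admissibility shows that both are potentially unramified twists of upper triangular representations with diagonal $1,\epsilon^{-1},\dots,\epsilon^{1-r}$. All such representations are semistable. Since $H^2(G_K,\mathbb Q_p(j))=0$ for $j\ge2$, we can interpolate the two by polynomials in one variable, one superdiagonal at a time. ∎

**Proposition 4.2.** *Let $l=p$, and let $\rho$ be potentially crystalline with distinct Hodge–Tate weights at each embedding. Then $\rho\approx\psi_1\oplus\dots\oplus\psi_r$ for characters $\psi_i$ of an open subgroup of $G_K$.*

*Proof.* Scaling an extension class joins a reducible representation to a direct sum. By induction on $r$, it is enough to join $\rho$ to a reducible representation. We freely enlarge $K$ and the coefficient field $E$.

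Let $X$ be the Fargues–Fontaine curve of $\mathbb C_p^\flat$ with coefficients in $E$ [FF]. It has a point $x_\sigma$ for each embedding $\sigma:E\to\mathbb C_p$, with completed local ring $B_{\rm dR}^+$ and uniformizer $\xi$. The $\varphi$-module $D$ of $\rho$ gives a bundle $\mathcal E$ with completed stalks $\mathcal E_\sigma=D_\sigma\otimes B_{\rm dR}^+$.

After a twist, the Hodge filtration gives lattices $\Lambda_\sigma\subset\mathcal E_\sigma$, each with distinct elementary exponents $\mu_{\sigma,i}\ge0$. They cut out the trivial subbundle $\rho\otimes\mathcal O_X$. Recall that $H^1$ vanishes for bundles with non-negative slopes. We divide all degrees by $[E:\mathbb Q_p]$, so that they do not change when $E$ grows.

Fix $k>\max\mu_{\sigma,i}$. A *frame* is a basis $(e_{\sigma,i})_i$ of $\mathcal E_\sigma/\xi^k$ for each $\sigma$. It defines the lattices $\Lambda_\sigma$ spanned by the $\xi^{\mu_{\sigma,i}}e_{\sigma,i}$.

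A *path* is a frame with coefficients in the ring $A$ of a connected affinoid in the $s$-line containing $0$ and $1$, such that
$$H^0(\mathcal E)\widehat\otimes A\longrightarrow\bigoplus_\sigma(\mathcal E_\sigma\widehat\otimes A)/\Lambda_\sigma\tag{4.1}$$
is surjective, with kernel free of rank $r$.

Such an affinoid can be chosen to avoid finitely many given points other than $0,1$ with values in untilts of $\mathbb C_p^\flat$. Indeed, these fields have residue field $\overline{\mathbb F}_p$ and value group $\mathbb Q$, so the points do not lie on the Berkovich segment from $0$ to $1$. In particular, two frames with the same lattices are joined by the linear path between them.

*Step 1: paths give crystalline families.* In the coordinates of the frame, (4.1) is a split surjection between fixed Banach modules. So any nearby frame is also a path.

By Colmez's theorem [Col], $\overline{\mathbb Q}_p$ is dense in $B_{\rm dR}^+/\xi^k$. We may therefore approximate the frame by one defined over $K'\otimes A$, with $K'/K$ finite. This new frame defines filtrations on $D$ over $K'$, and the kernel of (4.1) becomes a continuous representation of $G_{K'}$ over $A$. At each point the modified bundle has degree zero and no $H^1$, so it is trivial and the specialization is crystalline.

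A correction linear in $s$ lets us prescribe the approximations at both ends. So a chain of paths starting from the Hodge filtration gives a chain of crystalline families, ending at any algebraic frame close enough to the last one.

*Step 2: rank two.* Let $\mathcal Q$ have rank two. Consider two systems of lattices, both with cyclic quotients of lengths $k_\sigma>0$, and both cutting out trivial bundles. We show that a path joins them.

Choose sections $x,x'$ of the two trivial bundles which vanish nowhere as sections of $\mathcal Q$; generic sections have this property. The lattices are generated by $\xi^{k_\sigma}\mathcal Q_\sigma$ together with $x$, respectively $x'$. If $w=x\wedge x'$ is zero, they coincide.

Otherwise $x'=ux$ on the divisor $Z$ of $w$, for a unit $u$. Choose $A$ so that $1-s+su$ is invertible over $\mathcal O_Z\widehat\otimes A$, and put $x_s=(1-s)x+sx'$. We claim that
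$$0\to Ax_s\to H^0(\mathcal Q)\widehat\otimes A\xrightarrow{\ x_s\wedge\ }H^0(\det\mathcal Q)\widehat\otimes A\to0$$
is exact.

Given $f$ on the right, the vanishing of $H^1(\mathcal O_X)$ gives $y$ with $x\wedge y=(1-s+su)^{-1}f$ on $Z$. Then $x_s\wedge y-f\in Aw$, and $w=x_s\wedge(x'-x)$. This proves surjectivity. The kernel is computed at each point of $A$, where $x_s$ vanishes nowhere.

Now lift a section of $\det\mathcal Q$ which vanishes at no $x_\sigma$ to an element $y_s$. For the frame $(x_s,y_s)$, the map (4.1) is $x_s\wedge$ followed by restriction to the divisor $\sum k_\sigma x_\sigma$. So this frame is a path.

*Step 3: moving a flag.* Call a full flag of subbundles $\mathcal E_i\subset\mathcal E$ *adapted* to the lattices if two conditions hold:

* some frame defining the lattices is, after reordering, compatible with the flag;
* the induced modification of each $\mathcal E_i/\mathcal E_{i-1}$ has degree zero.

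A generic flag in the space of $\rho$ gives an adapted flag. Put $d_i=\deg\mathcal E_i/\mathcal E_{i-1}$.

Let $\mathcal Q=\mathcal E_{i+1}/\mathcal E_{i-1}$. Let $a$ and $b$ be the averages over $\sigma$ of the smaller and the larger of its two exponents. Then $a+b=d_i+d_{i+1}$ and $b-a\ge1$. Every line subbundle of $\mathcal Q$ has degree at most $b$.

Let $\mathcal L\subset\mathcal Q$ be a line subbundle with degree in $[a,b]$. After enlarging $E$, we can give $\mathcal L$ the larger exponent at some of the $\sigma$ and the smaller at the others, with average $\deg\mathcal L$. The resulting diagonal lattices cut out an extension of $\mathcal O_X$ by $\mathcal O_X$, which is trivial.

Step 2, applied to a twist of $\mathcal Q$, joins the old lattices of $\mathcal Q$ to these. Keeping the other frame vectors fixed gives a path for $\mathcal E$, since (4.1) is filtered by the corresponding maps for the graded pieces. So we may replace $\mathcal E_i$ by the preimage of $\mathcal L$, and the flag remains adapted.

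*Step 4: conclusion.* Among the flags reachable in this way, choose one for which $\sum\deg\mathcal E_i$ is within $\eta$ of its supremum. After enlarging $E$, each $\mathcal Q$ has a line subbundle of degree at least $(d_i+d_{i+1})/2$. Therefore $d_{i+1}\le d_i+2\eta$.

A subbundle of rank $j$ has degree at most the sum of the $j$ largest $d_i$. Hence $\deg\mathcal E_j$ is within $O(\eta)$ of the Harder–Narasimhan polygon at $j$.

If $\mathcal E$ is not semistable, take for $j$ a break point. For small $\eta$, the bundle $\mathcal E_j$ is then the Harder–Narasimhan subbundle, which comes from a $\varphi$-submodule $D'\subset D$.

If $\mathcal E$ is semistable of slope $d$, then all $d_i$ equal $d+O(\eta)$. Choose a $\varphi$-submodule $D'$ of rank one, with bundle $\mathcal L'$. For $i=r-1,\dots,1$, replace $\mathcal E_i$ by the saturation of $\mathcal E_{i-1}+\mathcal L'$, unless it already contains $\mathcal L'$. All graded degrees stay equal to $d+O(\eta)$, so these moves are allowed by $b-a\ge1$. We end with $\mathcal E_1=\mathcal L'$.

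In both cases, approximate the last frame by an algebraic frame compatible with $D'$. Then $D'$ is weakly admissible, and the representation is reducible. ∎

## 5. Families of global Galois representations

This section and the next prove the following theorem.

**Theorem 5.1.** *Let $p$ be any prime. Let $\rho_0,\rho_1$ be polarized representations of $G_F$, of rank $r\ge2$ and weight zero, which satisfy (R). Suppose that:*

1. *$\bar\rho_0\cong\bar\rho_1$;*
2. *$\rho_0$ and $\rho_1$ connect at every finite place;*
3. *$\rho_0$ is automorphic;*
4. *over some finite CM extension $F''/F$, the representation $\rho_1$ is automorphic and satisfies (R).*

*Then $\rho_1$ is automorphic.*

We may adjoin $p$-power roots of unity to $F$. We may also pass to a soluble CM extension with prescribed completions at finitely many places, linearly disjoint from a given finite extension [CHT, Lemma 4.1.2]. If the latter is large enough, (R) is preserved over both $F$ and $F''$.

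So assume that $\zeta_{p^2}\in F$, that $[F^+:\mathbb Q]$ is even, and that $F/F^+$ is unramified at finite places. Assume also that the set $S$ of places of $F^+$ which divide $p$, or above which some $\rho_i$ ramifies, splits in $F$. Put $L=F(\zeta_{p^\infty})$. The coefficient field $E$, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $k$, is enlarged as needed.

A polarized representation amounts to a homomorphism from $G_{F^+}$ to the group $\mathcal G_r$ of [CHT, §2.1]. The images of complex conjugations correspond to symmetric matrices.

### 5.1 A family over the cyclotomic tower

**Lemma 5.2.** *Let $H\to\Gamma$ be a surjection from a second countable profinite group onto a compact $p$-adic Lie group, with pro-$p$ kernel. A continuous homomorphism $G_{L^+}\to\Gamma$ lifts to $H$ if the image of each complex conjugation lifts to an involution.*

*Proof.* The group $G_L$ has $p$-cohomological dimension at most one. So for a finite $p$-primary $G_{L^+}$-module, restriction to the complex conjugations is injective on $H^2$. On $H^1$ it is surjective onto the locally constant families of classes [Sch].

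Lift through successive finite abelian kernels. The first property gives a lift at each stage. The second lets us adjust it so that the images of complex conjugations still lift to involutions of $H$. These adjustments can be chosen locally constant, because each intermediate group has finitely many conjugacy classes of involutions. ∎

We first choose lattices. The midpoint of a stable lattice and its dual is stable and self-dual.

Suppose its reduction has an irreducible totally isotropic subrepresentation $W$. Conjugate by a cocharacter adapted to $W\subset W^\perp$, evaluated at an element of small positive valuation. This replaces the reduction by the orthogonal sum of $W^\perp/W$ and the hyperbolic space on $W$.

Repeating this, we reach a sum of hyperbolic spaces and of pairwise non-isomorphic irreducible representations. Over $\overline{\mathbb F}_p$, such a sum is determined up to isometry by $\bar\rho_i$. We thus obtain $\varrho_0,\varrho_1:G_{F^+}\to\mathcal G_r(\mathcal O)$ with the same reduction.

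The character $\det\rho_1/\det\rho_0$ has $p$-power order and is inverted by $c$. By Lemma 5.2 for dihedral groups, it has an $r$-th root with the same properties over a finite layer of $L$. We twist $\rho_0$ by this root and rescale its pairing. Then $\varrho_0$ and $\varrho_1$ agree in $\mathcal G_r/\mathrm{SL}_r$. *All lifts below are required to have this same image in $\mathcal G_r/\mathrm{SL}_r$.*

Let $\Gamma$ be the image of $G_{L^+}$ under $(\varrho_0,\varrho_1)$. Choose topological generators consisting of images of elements of $G_L$, together with representatives of the conjugacy classes of images of complex conjugations. Let $B_0$ be the ring of universal lifts of their common reductions, involutions being lifted to involutions. Adjoin to it one further variable.

This ring is a complete local ring of a product of smooth schemes and of hypersurfaces $\det J=\mathrm{const}$ in spaces of symmetric matrices. These hypersurfaces have smooth generic fibre and generically smooth special fibre, also when $p=2$. So $B_0$ is a normal domain, and its generic fibre is smooth and connected.

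The representations $\varrho_0,\varrho_1$ give points $s_0,s_1:B_0\to\mathcal O$, where the extra variable is sent to $0$ and $\varpi$. Thus $B_0$ surjects onto $\mathcal O\times_k\mathcal O$.

Consider the closed subgroups of $\mathcal G_r(B_0)$ which map onto $\Gamma$ and contain an involution above the image of each complex conjugation. The universal lifts generate one. Let $H$ be a minimal one inside it; then $H$ is topologically finitely generated. Lemma 5.2 gives a lift
$$\varrho:G_{L^+}\to H$$
of $(\varrho_0,\varrho_1)$, which is surjective by minimality. Let $H_0\subset\mathrm{GL}_r(B_0)$ be the image of $G_L$.

**Lemma 5.3.** *There are finitely many $g_j\in H_0$, and $\delta\in B_0$ with $s_0(\delta)s_1(\delta)\ne0$, with the following properties.*

1. *The discriminant of each $g_j$ divides $\delta$, and the span of the $g_j$ contains $\delta M_r(B_0)$.*
2. *For every discrete $B_0$-module $M$, the element $\delta$ kills $H^0(H_0,\mathfrak{sl}_r\otimes M)$. It also kills the class of each cocycle $u:H_0\to\mathfrak{sl}_r\otimes M$ with $\mathrm{tr}(u(g_j)g_j)=0$ for all $j$.*

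*Proof.* By (R), the elements with distinct eigenvalues at both $s_0$ and $s_1$ are dense in $H_0$, and they span the matrix algebra at both points. This gives (1) and the statement on $H^0$.

Since $H_0$ is finitely generated, cocycles are represented by a finite $B_0$-module $\Omega$. The traces $\mathrm{tr}(u(g)g)$ define elements $\tau(g)\in\Omega$, continuous in $g$. Choose the $g_j$ so that, at both points, the $\tau(g_j)$ span the same $E$-vector space as all the $\tau(g)$.

A first order deformation of an irreducible representation with constant trace is trivial. So the map $\Omega/(\tau(g_j))\to\mathfrak{sl}_r^*\otimes B_0$ dual to the coboundary map is an isomorphism on the fibres at both points. Its target is free, so it is an isomorphism on both localizations. Take $\delta$ divisible by the square of an element killing its kernel and cokernel. ∎

### 5.2 Families over number fields

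For $v\in S$, choose a place of $F$ above $v$ and a family $\rho_v$ connecting $\rho_0$ and $\rho_1$ there. After changing bases, shrinking the decomposition group $G_v$ and twisting, we may assume three things: $\rho_v$ is congruent to $1$ modulo $\varpi$, its determinant is $\det\rho_0$, and it specializes to the given matrices of $\rho_0$ and $\rho_1$.

Take the product of the bases of these families with the generic fibre of $B_0$. The locus $\delta\ne0$ is connected, so the two points lie in a connected affinoid inside it. Pass to a connected finite étale cover on which the $g_j$ have their eigenvalues, and lift the two points. Call its ring $A$; it is a domain.

Let $B\subset A$ be the closed $\mathcal O$-algebra generated by a suitable finite set of topologically nilpotent elements. It is a complete local domain, flat over $\mathcal O$, with points $s_0,s_1$. We can choose the generators so that:

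* $B$ receives $B_0$, the families $\rho_v$ and the eigenvalues of the $g_j$;
* $\delta$ divides a power of $\varpi$ in $B$;
* a power of the maximal ideal of $B_0$ maps into $\varpi B$, and each $\rho_v$ has finite image modulo every power of $\varpi$.

For the last condition we adjoin elements $x^a/\varpi$, with $x$ topologically nilpotent and $a$ large. Put $\mathfrak J=\ker s_0\cap\ker s_1\subset B$.

*Now* fix an even integer $C$, large in terms of these data. Modulo $\varpi^C\mathfrak J$, the homomorphism $\varrho$ is a section over $G_{L^+}$ of an extension of $G_{F^+}$ by a finite group. It therefore extends to a finite layer of $L^+$.

After a further soluble base change, we obtain
$$\varrho^{(0)}:G_{F^+,S}\to\mathcal G_r(B/\varpi^C\mathfrak J),$$
lifting $(\varrho_0,\varrho_1)$ and equal to $\rho_v$ on $G_v$ for $v\in S$. For the last property it suffices to make both trivial modulo $\varpi^C$ on $G_v$. By linear disjointness, the image of $G_L$ modulo $\varpi^C$ is still that of $H_0$. We keep the names $F,L,S$ after this base change.

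**Proposition 5.4.** *For every large $\nu$ there is a set $Q=Q_\nu$ of places outside $S$, split in $F$, with $q_v\equiv1\pmod{p^{2\nu}}$ and with cardinality independent of $\nu$, and a homomorphism*
$$\varrho_\nu:G_{F^+,S\cup Q}\to\mathcal G_r(B/\varpi^\nu)$$
*with the following properties.*

1. *It specializes to $\varrho_0$ and $\varrho_1$ under $s_0$ and $s_1$.*
2. *For $v\in S$, its restriction to $G_v$ is conjugate to $\rho_v$.*
3. *For $v\in Q$, its characteristic polynomials on $G_v$ are those of a sum of characters $\alpha_{v,i}$. These specialize to the eigencharacters of $\rho_0$ and $\rho_1$, and their orders on inertia divide $p^\nu$. The differences of their values on Frobenius divide a fixed power of $\varpi$.*

*Proof.* Below, $b$ denotes a bound which depends on $B,\delta,r$ but not on $C$, $F$ or $\nu$. Let
$$W=\mathfrak{sl}_r\otimes\mathfrak J/\varpi^{C/2}\mathfrak J,$$
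with the action given by $\varrho^{(0)}$.

*Choice of $Q$.* All cocycles $G_{F^+,S}\to W^\vee(1)$ factor through one finite Galois group, which we enlarge so that $\varrho^{(0)}$ modulo $\varpi^C$ does too. Consider the elements of this group which come from $G_L$ and act as some $g_j$ modulo $\varpi^C$. For each of them choose a place with that Frobenius, split in $F(\zeta_{p^{2\nu}})$. These places form $Q$.

Let $\mathrm{Sel}$ be the group of classes in $H^1(G_{F^+,S},W^\vee(1))$ which vanish at $Q$ and at infinity. We claim that $\varpi^b$ kills it.

Up to a factor $r$, the $G_L$-module $W^\vee(1)$ has the form $\mathfrak{sl}_r\otimes M$. A cocycle $u$ representing a class in $\mathrm{Sel}$ satisfies $\mathrm{tr}(u(\gamma)g_j)=0$ for all $\gamma\in G_L$ acting as $g_j$. Comparing two such $\gamma$ and using Lemma 5.3(1), we see that $\delta u$ vanishes on the elements acting trivially. So $\delta u$ is a cocycle of $H_0$. Lemma 5.3(2) and inflation–restriction prove the claim.

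Poitou–Tate duality gives the exact sequence
$$H^1(G_{F^+,S\cup Q},W)\to\bigoplus_{v\in S}H^1(G_v,W)\to\mathrm{Sel}^\vee\to H^2(G_{F^+,S\cup Q},W)\to\bigoplus_vH^2(G_v,W).\tag{5.1}$$

*Iteration.* Let $C\le m<2\nu$. Suppose we have a lift of $(\varrho_0,\varrho_1)$ modulo $\varpi^m\mathfrak J$, unramified outside $S\cup Q$, which satisfies (2) and is congruent to $\varrho^{(0)}$ modulo $\varpi^{C/2}\mathfrak J$. Its reduction modulo $\varpi^{m-b}\mathfrak J$ lifts locally everywhere, to the precision needed below:

* At $v\in S$, use a conjugate of $\rho_v$.
* At a real place, lift the symmetric matrix and rescale it by an $r$-th root to restore its determinant.
* At $v\in Q$, the images of Frobenius and of tame inertia commute. Lift Frobenius. By Hensel's lemma its eigenvalues lie in $B$, and its eigenprojectors have bounded denominators. Project the inertia generator onto the centralizer and correct the determinant. The commuting pair obtained satisfies the tame relation, because $q_v\equiv1\pmod{p^{2\nu}}$.

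Try to lift globally from modulus $\varpi^{m-b}\mathfrak J$ to $\varpi^{m-b+C/2}\mathfrak J$. The kernel is $W$. The obstruction is locally trivial, so by (5.1) it is killed by $\varpi^b$. Lowering both exponents by $b$ multiplies the obstruction by $\varpi^b$, so a lift then exists.

Its difference from the local lifts at $S$ lies in $\bigoplus_SH^1(G_v,W)$. After lowering both exponents by $b$ again, (5.1) lets us correct this difference by a global class.

We have gained $C/2-3b>0$ in precision, and changed the old lift only modulo $\varpi^{m-3b}\mathfrak J$. Start with $\varrho^{(0)}$ and repeat until the exponent reaches $2\nu$. The local construction at $Q$ then gives (3). ∎

## 6. Automorphy along a family

We finish the proof of Theorem 5.1. The field $F$ is now fixed, and *bounded* means independent of $\nu$ and $m$.

Let $\mathbf G$ be the definite unitary group of rank $r$ for $F/F^+$ which is quasi-split at all finite places. Take Iwahori level at $S$, a small level at one auxiliary split place to ensure neatness, and hyperspecial level elsewhere. Add the auxiliary place to $S$, and choose the sets $Q$ to avoid it. By our base changes and [Lab], $\rho_0$ occurs at this level.

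At $v\in Q$, take the subgroup of the Iwahori subgroup with quotient $(\mathbb Z/p^\nu)^r$, and let $\Delta$ be the product of these quotients. Let $M_\nu$ be the module of $\mathcal O$-valued forms of this level, localized at $\bar\rho_0$. It is free over $\mathcal O[\Delta]$, and its coinvariants $M_\nu^{\rm Iw}$ are the forms of Iwahori level at $Q$.

Let $P_\nu$ be the ring of conjugate self-dual pseudodeformations of $\bar\rho_0$ which are unramified outside $S\cup Q$ and semistable at $p$ with weights in $[0,r-1]$. It acts on $M_\nu$. We use three results of [NT, §2 and Theorem A].

* The number of topological generators of $P_\nu$ is bounded.
* At an absolutely irreducible point $\rho$, the trace maps the semistable Selmer group of $\mathrm{ad}\,\rho/\varpi^m$ for $S\cup Q$ to the derivations $P_\nu\to\mathcal O/\varpi^m$. Its kernel and cokernel have exponent bounded in terms of the image of $\rho$. The Selmer groups for $S$ have bounded exponent if $H^1_{g,S}(F^+,\mathrm{ad}\,\rho)=0$.
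* This last group vanishes if $\rho$ is automorphic and $\rho(G_L)$ is enormous.

Condition (R) implies enormity, since the eigenprojectors of the elements with distinct eigenvalues span the matrix algebra. So the vanishing holds for $\rho_0$. It also holds for $\rho_1$, by restriction to $F''$.

Let $R_\nu$ be obtained from $P_\nu$ by adjoining, for $v\in Q$, characters $\alpha_{v,1},\dots,\alpha_{v,r}$ of $F_v^\times$ whose restrictions to the units factor through $\Delta$. We impose that their sum has the universal characteristic polynomials on the Weil group at $v$.

The ring $R_\nu$ acts on $M_\nu$, the new generators acting by the normalized Hecke operators of the diagonal torus. For $m\le\nu$, Proposition 5.4 gives a map $R_\nu\to B_m:=B/\mathfrak m_B^m$. Put
$$I=\ker\bigl(R_\nu\otimes_{\mathcal O[\Delta]}B_m\to B_m\bigr).$$
This ideal has a bounded number $d$ of generators.

**Lemma 6.1.** *For $i=0,1$, the module $(I/I^2)\otimes_{s_i}\mathcal O/\varpi^m$ has bounded exponent.*

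*Proof.* Its dual consists of the derivations $R_\nu\to\mathcal O/\varpi^m$ at $\rho_i$ which kill $\Delta$. Up to a bounded factor, the restriction of such a derivation to $P_\nu$ comes from a Selmer cocycle $u$.

Let $\phi$ be a Frobenius element and $\sigma$ a generator of tame inertia at $v\in Q$. The derivation takes the same value on the traces of $\sigma\phi^a$ and $\phi^a$. So $\mathrm{tr}(u(\sigma)\rho_i(\phi)^a)=0$ for all $a$. The tame relation shows that $u(\sigma)$ commutes with $\rho_i(\phi)$, whose discriminant has bounded valuation. Hence $u(\sigma)$ has bounded order.

A bounded multiple of $u$ thus lies in the Selmer group for $S$, which has bounded exponent. Finally, the derivatives of the $\alpha_{v,j}(\phi)$ are determined by that of the characteristic polynomial, up to the discriminant. ∎

Pass to a subsequence of $\nu$ such that, for each $m$, the quotient $I/I^2$ of $B_m^d$ is eventually constant. The limit over $m$ is a finite $B$-module. By Lemma 6.1 it vanishes at the primes $\ker s_0$ and $\ker s_1$. It is therefore killed by some $\eta\in B$ with $s_0(\eta)s_1(\eta)\ne0$.

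For each $m$, choose $\nu$ so large that $\eta I\subset I^2$. The determinant trick gives an element $e$ with
$$e\equiv\eta^d\pmod I,\qquad eI=0,\qquad e^2=\eta^de.\tag{6.1}$$
We view $e$ as a matrix acting on the free $B_m$-module $M_\nu\otimes_{\mathcal O[\Delta]}B_m$. Both specializations of this module equal $M_\nu^{\rm Iw}/\varpi^m$.

*At $s_0$.* The automorphic representation attached to $\rho_0$ is an irreducible unramified principal series at each $v\in Q$. So it contains an eigenvector for every ordering of the Frobenius eigenvalues. Thus $s_0(e)$ acts by $s_0(\eta)^d$ on a primitive vector. For large $m$, some entry $x_m$ of $e$ has $s_0(x_m)$ of bounded valuation.

*At $s_1$.* Suppose that $\rho_1$ is not automorphic. Only finitely many eigensystems occur at our original level, and since $\rho_1$ is irreducible, none of them is that of $\rho_1$. Choose a polynomial $f$ in traces of elements of $G_F$ which vanishes on all of them but not on $\rho_1$. The element
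$$f\cdot\prod_{v\in Q}\prod_{i\ne j}\bigl(\alpha_{v,i}(\phi)-q_v\alpha_{v,j}(\phi)\bigr)$$
kills $M_\nu^{\rm Iw}$. Indeed, a representation with an Iwahori-fixed vector is spherical unless two of its Satake parameters have ratio $q_v$.

The value of this element at $\rho_1$ has bounded valuation. By $eI=0$, the element acts on the image of $s_1(e)$ through that value. Hence $s_1(e)\equiv0\pmod{\varpi^{m-a}}$ for a bounded $a$.

Put $\mathfrak p=\ker s_1$. From $e^j=\eta^{d(j-1)}e$ we get
$$\eta^{d(j-1)}x_m\in(\mathfrak p,\varpi^{m-a})^j+\mathfrak m_B^m\qquad\text{for all }j.$$
Since $B$ is compact, lifts of the $x_m$ have a limit point $x\in B$. Then $s_0(x)\ne0$, and $\eta^{d(j-1)}x\in\mathfrak p^j$ for all $j$.

As $\eta\notin\mathfrak p$, Krull's intersection theorem gives $x=0$ in $B_{\mathfrak p}$. But $B$ is a domain, so $x=0$, a contradiction. Hence $\rho_1$ is automorphic, and soluble descent proves Theorem 5.1. ∎

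## 7. Change of component at $p$

**Proposition 7.1.** *Let $\rho$ be a polarized, potentially automorphic $p$-adic representation of $G_F$, of rank $r\ge2$ and weight zero. Suppose that it is Steinberg at the places of a non-empty set $\Sigma$ and good elsewhere. Then $\rho$ is automorphic in each of the following cases.*

* *(a) $\bar\rho\cong\bar\rho'$, where $\rho'$ is automorphic of weight zero, Steinberg at $\Sigma$, and good at all other places prime to $p$.*
* *(b) $\bar\rho$ is trivial, and $\Sigma$ contains no place above $p$.*

*Proof.* By Lemma 2.1 we may make any soluble CM base change. So assume that $\zeta_p\in F$, that $F/F^+$ is unramified at finite places, and that the places in $\Sigma$ or above $p$ are split over $F^+$. Assume that $\rho$ and $\rho'$ are unramified at all other places, and unipotently ramified or semistable at $\Sigma$. We may also take $[F^+:\mathbb Q]$ and the number of places below $\Sigma$ to be even.

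Choose one place in each conjugate pair above $p$, and let $S'$ be the set of chosen places outside $\Sigma$.

*A congruent form.* There is a definite unitary group which is the unit group of a division algebra at the places below $\Sigma$, and quasi-split at the other finite places. We use base change and descent for this group as in [CHT, §3.3] and [HT, §VI.2].

The eigensystem $\bar\rho$ occurs in its forms modulo $p$, with maximal level outside $S'$. In case (a) this is because $\rho'$ descends. In case (b), use the constant function.

At $v\in S'$, take the level $1+\mathfrak p_v^aM_r(\mathcal O_{F_v})$ for a large $a$. It carries a character of $p$-power order which occurs only in supercuspidal representations, namely one given by a minimal stratum for the unramified extension of degree $r$. For such congruences see [FS].

Use this character, and the algebraic representation corresponding to the Hodge–Tate weights $0,r,\dots,r(r-1)$ at $S'$. For large $a$ the level is neat and the coefficient system is trivial modulo the maximal ideal. So $\bar\rho$ lifts to a form of this type, whose base change is cuspidal if $S'\neq\emptyset$.

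We obtain an automorphic $\rho''$ with $\bar\rho''\cong\bar\rho$, Steinberg at $\Sigma$ and good elsewhere. It has the above weights at $S'$, and weight zero at the places of $\Sigma$ above $p$. If $S'$ is empty, take $\rho''=\rho'$.

*The tensor product.* By Proposition 4.2 and a base change, for $v\in S'$ we have
$$\rho|_{G_{F_v}}\approx\bigoplus_i\psi_{v,i},\qquad\rho''|_{G_{F_v}}\approx\bigoplus_i\psi''_{v,i}.$$
Let $\rho$ be automorphic over $F''$. Choose a cyclic CM extension $M/F$ of degree $r$, split above $p$ and linearly disjoint from $F''(\zeta_{p^\infty})$.

By [BLGGT, Lemma A.2.5] there are algebraic characters $\chi,\chi''$ of $G_M$ with $\chi\chi^c=\chi''\chi''^c=\epsilon^{-r(r-1)}$ and the following weights.

* At the $r$ places above $v\in S'$, the weights of $\chi$ are those of the $\psi''_{v,i}$, and the weights of $\chi''$ are those of the $\psi_{v,i}$.
* Above the other chosen places, both characters have the weights $0,r,\dots,r(r-1)$.

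Twisting by Teichmüller characters makes both residually trivial. We number the places so that, above one fixed embedding of $F$, the weights of each character increase in the cyclic order of $\mathrm{Gal}(M/F)$.

Put
$$\rho_1=\rho\otimes\mathrm{Ind}_M^F\chi,\qquad\rho_0=\rho''\otimes\mathrm{Ind}_M^F\chi''.$$
These are polarized of rank $r^2$ and weight zero, and they have the same semisimplified reduction. At $v\in S'$ both are related by $\approx$ to $\bigoplus\psi_{v,i}\psi''_{v,j}$. At the other places they connect by Lemma 4.1 and duality.

We check (R) for $\rho_1$; the argument also applies to $\rho_0$, and over $F''$. Take a subgroup of $\mathrm{Gal}(M/F)$, and form the products of the conjugates of $\chi$ over its cosets. By our ordering, the ratio of two such products has a non-zero weight. It is inverted by $c$, so it has infinite order on $G_{M(\zeta_{p^\infty})}$.

For the trivial subgroup, this and Lemma 2.1 give irreducibility. In general it shows that elements with distinct eigenvalues are dense in $\mathrm{Ind}\,\chi(G_{F(\zeta_{p^\infty})})$. The Zariski closure of the joint image of $\rho$ and $\mathrm{Ind}\,\chi$ contains the derived group of the identity component of the first factor. So by Lemma 2.1, each of its components contains pairs $(zg,h)$ with $z$ scalar, $g$ arbitrary in the principal $\mathrm{SL}_2$, and $h$ having distinct eigenvalues. For generic $g$, the tensor product $zg\otimes h$ has distinct eigenvalues. This proves (R).

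By cyclic automorphic induction, $\rho_0$ is automorphic, and $\rho_1$ is automorphic over $F''$. Theorem 5.1 shows that $\rho_1=\mathrm{Ind}_M^F(\rho\otimes\chi)$ is automorphic. By [BLGGT, Lemma 2.2.4], so is $\rho|_{G_M}\otimes\chi$. Untwisting and descending gives the result. ∎

## 8. Proof of Theorems 1.1 and 1.2

Let $F=K(\zeta_m)$ and $\rho=\rho_{\beta,t}$. We prove that $\rho$ is automorphic whenever $U(v_0,p)$ holds at some place $v_0$, for all $p$ prime to $v_0$.

By Proposition 3.1(3), this covers Theorem 1.2. It also covers $\beta^D$ and $t=\psi^{-N}$ in Theorem 1.1, since $|N\psi|_{v_0}>1$ means $|t|_{v_0}<|N^N|_{v_0}$. Theorem 1.1 then follows from (2.1) and soluble descent from $K(\zeta_N)$ to $K$.

By Proposition 3.1(1) and Lemma 2.1, $\rho$ is irreducible for every coefficient prime. By [BLGGT, Proposition 5.3.2], its reduction modulo $\ell$ is irreducible on $G_{F(\zeta_\ell)}$ for a set of primes $\ell$ of density one.

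Fix such a prime $\ell>2(r+1)$, prime to $m$ and $v_0$ and unramified in $F$. We also require that $t$ be a unit above $\ell$ and that $\rho$ be crystalline there. By Fontaine–Laffaille theory, the $\ell$-adic $\rho$ is potentially diagonalizable above $\ell$ [BLGGT, Lemma 1.4.3].

**The chain of congruences.** Let $p_1,\dots,p_k$ be the primes dividing $m$. Put
$$\beta^{(0)}=\beta+\left(\tfrac1\ell,\tfrac2\ell,\dots,\tfrac r\ell\right),$$
and obtain $\beta^{(j)}$ from $\beta^{(j-1)}$ by deleting the $p_j$-primary parts. Every $\beta^{(j)}$ is separated, and $\beta^{(k)}$ has order $\ell$.

Let $\rho^{(j)}=\rho_{\beta^{(j)},t}$ over $F(\zeta_\ell)$, and let $\Sigma_j$ be the set of its Steinberg places. Proposition 3.1 and Lemma 2.2 give the following.

* $\rho^{(j)}$ is good outside $\Sigma_j$. Every $v\in\Sigma_j$ has $|t|_v<1$, so it does not divide $\ell$.
* $\Sigma_0$ is the set of places where $U(v,\ell)$ holds for $\beta$. So it is non-empty, and it is the preimage of a set $\Sigma$ of places of $F$.
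* $\Sigma_{j-1}$ and $\Sigma_j$ agree away from $p_j$, by the criterion $U(v,p_j)$.
* Above $p_j$ we have $\Sigma_{j-1}\subset\Sigma_j$, because the order of $\beta^{(j)}$ is prime to $p_j$.

In particular each $\rho^{(j)}$ is irreducible and potentially automorphic.

Modulo $\ell$, the representation $\rho^{(k)}$ is trivial. So it is automorphic by Proposition 7.1(b). If $\rho^{(j)}$ is automorphic, then so is $\rho^{(j-1)}$, by Proposition 7.1(a) with $p=p_j$. Therefore $\rho^{(0)}$ is automorphic.

**The last congruence.** The $\ell$-adic representations $\rho^{(0)}$ and $\rho$ are congruent. However, $\rho$ may have other monodromy types, for instance at the primes of conifold reduction. We pass through an intermediate lift.

We use three theorems of [BLGGT]. They apply to a CM field not containing $\zeta_\ell$, with $\ell\geq2(r+1)$, and to a polarized residual representation which stays irreducible after adjoining $\zeta_\ell$.

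* *Theorem 4.3.1.* Given local lifts at a finite set of split places containing the ramified places and those above $\ell$, regular and potentially diagonalizable above $\ell$, there is a global polarized lift on the same local components and unramified elsewhere.
* *Theorem 4.5.1.* Every regular, potentially diagonalizable polarized lift is potentially automorphic.
* *Theorem 4.2.1.* If one such lift is automorphic, then all are.

Choose a soluble CM extension $F_0/F$, linearly disjoint from the field cut out by $\bar\rho$ and $\zeta_\ell$. We require that the places above $\ell$, the places above $\Sigma$, and the places above those where $\rho$ ramifies be split over $F_0^+$. At those prime to $\ell$, we also require that $\bar\rho$ be trivial and $q_v\equiv1\pmod\ell$.

Prescribe a Steinberg lift above $\Sigma$, the lift $\rho$ above $\ell$, and the trivial lift at the other places just listed. We obtain a potentially automorphic lift $\rho^\flat$ of $\bar\rho|_{G_{F_0}}$, of weight zero.

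Its local representations are pure. So away from $\ell$, they and the prescribed lifts are smooth points of the same components, and they agree on inertia [BLGGT, §1.3]. Thus $\rho^\flat$ is Steinberg above $\Sigma$ and good elsewhere.

Apply Proposition 7.1(a) over $F_0(\zeta_\ell)$, with $p=\ell$ and $\rho'=\rho^{(0)}$. It shows that $\rho^\flat$ is automorphic over $F_0(\zeta_\ell)$, and hence over $F_0$. By [BLGGT, Theorem 4.2.1], $\rho|_{G_{F_0}}$ is automorphic. Soluble descent to $F$ completes the proof. ∎

## References

[ANT] P. Allen, J. Newton, J. Thorne, *Automorphy lifting for residually reducible $l$-adic Galois representations, II*, Compos. Math. 156 (2020).

[Ber] V. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS 78 (1993).

[BLGGT] T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, *Potential automorphy and change of weight*, Ann. of Math. 179 (2014).

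[BLL] R. Bartlett, B. V. Le Hung, B. Levin, *Resolutions of spaces of crystalline representations and modularity*, arXiv:2604.17466.

[CHT] L. Clozel, M. Harris, R. Taylor, *Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations*, Publ. Math. IHÉS 108 (2008).

[Col] P. Colmez, *Une construction de $B_{\rm dR}^+$*, Rend. Semin. Mat. Univ. Padova 128 (2012).

[Dar] H. Darmon, *Rigid local systems, Hilbert modular forms, and Fermat's last theorem*, Duke Math. J. 102 (2000).

[DT] A. Dotto, J. Thorne, *On the modularity of residually reducible Galois representations of rank 2*, arXiv:2610.41764.

[FF] L. Fargues, J.-M. Fontaine, *Courbes et fibrés vectoriels en théorie de Hodge $p$-adique*, Astérisque 406 (2018).

[FKP] N. Fakhruddin, C. Khare, S. Patrikis, *Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations*, Duke Math. J. 170 (2021).

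[FS] J. Fintzen, S. W. Shin, *Congruences of algebraic automorphic forms and supercuspidal representations*, Camb. J. Math. 9 (2021).

[GPR] F. Golfieri Madriaga, A. Pacetti, F. Rodriguez Villegas, *On rank 2 hypergeometric motives*, arXiv:2603.17978.

[HM] *On modularity of totally real rank 2 hypergeometric motives and Darmon's program*, arXiv:2612.18507.

[HSBT] M. Harris, N. Shepherd-Barron, R. Taylor, *A family of Calabi–Yau varieties and potential automorphy*, Ann. of Math. 171 (2010).

[HT] M. Harris, R. Taylor, *The geometry and cohomology of some simple Shimura varieties*, Ann. of Math. Studies 151 (2001).

[K1] N. Katz, *Exponential sums and differential equations*, Ann. of Math. Studies 124 (1990).

[K2] N. Katz, *Rigid local systems*, Ann. of Math. Studies 139 (1996).

[K3] N. Katz, *Another look at the Dwork family*, Progr. Math. 270 (2009).

[Kis] M. Kisin, *Potentially semi-stable deformation rings*, J. Amer. Math. Soc. 21 (2008).

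[Lab] J.-P. Labesse, *Changement de base CM et séries discrètes*, in *On the stabilization of the trace formula*, International Press (2011).

[MN] H. Movasati, Y. Nikdelan, *Gauss–Manin connection in disguise: Dwork family*, arXiv, March 2016.

[NT] J. Newton, J. Thorne, *Adjoint Selmer groups of automorphic Galois representations of unitary type*, J. Eur. Math. Soc. 25 (2023).

[PT] S. Patrikis, R. Taylor, *Automorphy and irreducibility of some $l$-adic representations*, Compos. Math. 151 (2015).

[Sch] C. Scheiderer, *Real and étale cohomology*, Lecture Notes in Math. 1588 (1994).

[Th] J. Thorne, *Towards the Fontaine–Mazur conjecture for $\mathrm{GL}_2$*, arXiv:2608.07186.

[TY] N. Tsuzuki, T. Yamauchi, *Automorphy of mod 2 Galois representations associated to the quintic Dwork family and reciprocity of some quintic trinomials*, preprint (2020).
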